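\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal A}
\newcommand{\calH}{\mathcal H}
\newcommand{\calN}{\mathcal N}
\newcommand{\calO}{\mathcal O}
\newcommand{\calX}{\mathcal X}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\op}{\operatorname}
\newcommand{\Sp}{\op{Sp}}
\newcommand{\Sym}{\op{Sym}}
\newcommand{\Sing}{\op{Sing}}
\newcommand{\codim}{\op{codim}}
\newcommand{\tr}{\op{tr}}
\newcommand{\ord}{\op{ord}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[A superlinear bound for the Andreotti-Mayer loci]{Relations among theta Hessians, and a superlinear bound for the codimension of the Andreotti-Mayer loci}
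\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a family of simple principally polarized abelian varieties whose theta divisors are singular in dimension at least $k\ge1$ has codimension at least $\frac1{22}\sqrt{kg^3}-2g$ in $\calA_g$. The previously published lower bounds for the Andreotti-Mayer loci, and the conjectured ones, do not grow with $g$. We also show that up to a constant times $g^{3/2}$ linearly independent singular points of the theta divisor impose independent conditions on a simple abelian variety, and that a non-torsion triple point imposes a number of conditions quadratic in $g$. The proofs combine the heat equation, the Ax-Schanuel theorem, the top Chern classes of the Hodge bundle, and degenerations of torus rank one.
\end{abstract}
\maketitle

\section{Introduction}
Let $\calA_g$ be the moduli space of complex principally polarized abelian varieties (ppav) of dimension $g$. In their work on the Schottky problem, Andreotti and Mayer \cite{AM} introduced the loci
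$$
 N_k:=\{(A,\Theta)\in\calA_g\mid \dim\Sing\Theta\ge k\},
$$
and showed that Jacobians fill a component of $N_{g-4}$. The two ends of this chain of subvarieties are now understood. The locus $N_0$ is a divisor, with two components for $g\ge4$, by Beauville \cite{Be} and Debarre \cite{De}. Ein and Lazarsfeld \cite{EL} identified $N_{g-2}$ with the locus of products. Very recently Huang and Jiang \cite{HJ}, and Meng and Popa \cite{MP}, showed that the remaining points of $N_{g-3}$ are hyperelliptic Jacobians.

In between, even the order of magnitude of the codimension has been unknown. Mumford \cite{Mu2} proved that $N_1$ contains no divisor. Ciliberto and van der Geer \cite{CG1,CG2} obtained the bound $\codim N_k\ge k+2$ for $1\le k\le g-3$, and $k+3$ for $k>g/3$. They conjectured that a component whose general member has endomorphism ring $\ZZ$ has codimension at least $\binom{k+2}2$. Grushevsky and Hulek \cite{GH} described the semi-abelic varieties of small torus rank with the case $k=2$ in view, and stated as a conjecture that components of $N_2$ parameterizing simple ppav have codimension at least $5$.

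None of these bounds grows with $g$, although the Jacobians in $N_k$ have codimension about $g^2/2$. Our main result is a bound that grows faster than linearly, for every $k\ge 1$.

\begin{thm}\label{thm:main}
Let $k\ge1$, and let $M\subset N_k$ be an irreducible subvariety whose very general member is a simple abelian variety. Then
$$
 \codim_{\calA_g}M\ \ge\ \frac1{22}\sqrt{kg^3}-2g.
$$
\end{thm}

This proves the conjecture of Grushevsky and Hulek for $g\ge1000$. For large $g$ it gives the inequality conjectured by Ciliberto and van der Geer, in strict form, for all $k\le g/6$. Simplicity cannot be omitted, since products with an elliptic factor lie in $N_{g-2}$ and have codimension $g-1$. The theorem says that all large components of $N_k$ come from abelian subvarieties in this way. Indeed, containing an abelian subvariety of dimension $h$ is a condition of codimension $h(g-h)$, and so we get the following.

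\begin{cor}
Let $k\ge1$. Every ppav in a component of $N_k$ of codimension less than $\frac1{22}\sqrt{kg^3}-2g$ contains a non-zero abelian subvariety of dimension less than $\sqrt{kg}/11$.
\end{cor}

The same method applies to isolated singularities. Theta divisors are always taken to be symmetric.

\begin{thm}\label{thm:nodes}
Let $M\subset\calA_g$ be irreducible. Suppose that its very general member is simple, and has $n$ singular points on its theta divisor that are linearly independent over $\ZZ$. If $n\le g^{3/2}/27-g$, then $\codim M\ge n$.
\end{thm}

We deduce both theorems from a statement about triple points, by which we mean points of multiplicity at least three. The loci of ppav with such points were studied in \cite{GSM,GH}, in particular the locus $I^{(g)}$ where the triple point is an odd two-torsion point. All components of $I^{(g)}$ have codimension at most $g$. Non-torsion triple points are much rarer.

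\begin{thm}\label{thm:triple}
Let $g\ge20$ and let $M\subset\calA_g$ be irreducible. Suppose that its very general member is simple, and has a non-torsion triple point on its theta divisor. Then $\codim M\ge\frac2{25}(g-20)^2$.
\end{thm}

The order of growth in theorem \ref{thm:triple} is optimal. We do not know whether, for fixed $k$, the exponent $3/2$ in theorem \ref{thm:main} can be raised to $2$; see remark \ref{rem:exponent}. No effort has been made to optimize the constants.

\smallskip
Several of our ingredients come from earlier work. The use of Hessians of the theta function as conormal vectors goes back to \cite{AM,Mu2,CG1}. The Ax-Schanuel theorem of Mok, Pila and Tsimerman \cite{MPT} and of Gao \cite{Ga2} was applied to ranks of period and Betti maps in \cite{ACZ,Ga2}. Cutting a family by loci of non-simple ppav follows Colombo and Pirola \cite{CP} and Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{GMST}. Discarding boundary terms by means of $\lambda_g$ and $\lambda_g\lambda_{g-1}$ is familiar from Faber's work on moduli of curves; for $\calA_g$ see \cite{vdG,CMOP}. Forcing a coefficient of a linear relation among conormal vectors to vanish is in the spirit of Zak's theorem on tangencies \cite{Za}. The main new point, proposition \ref{prop:zero}, is that such a coefficient can be made to vanish in codimension one while the family stays generic, so that the argument can be repeated many more than $g$ times.

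\section{Theta functions and their Hessians}
We write $d_g:=g(g+1)/2$. For $\tau$ in the Siegel space $\calH_g$ and $z\in\CC^g$ let
$$
 \theta(\tau,z):=\sum_{a\in\ZZ^g}\exp(\pi i\,a^t\tau a+2\pi i\,a^tz).
$$
If $Q=(\partial_{z_i}\partial_{z_j}\theta)$ is the Hessian matrix, the heat equation reads
\begin{equation}\label{heat}
 d_\tau\theta=\tfrac1{4\pi i}\tr(Q\,d\tau).
\end{equation}
Our theorems are unaffected by finite covers. From now on $\calA_g$ therefore denotes the moduli space with full level $8$ structure. It carries a universal family $\calX_g$, on which $\theta$ defines a divisor $\Theta$. The fiber power $\calX_g^n$ is uniformized by $\calH_g\times(\CC^g)^n$, with coordinates $(\tau,z_1,\dots,z_n)$, and $\calX_g^0=\calA_g$. We denote by $\EE$ the Hodge bundle and by $\lambda_i$ its Chern classes.

A {\it family} with $n$ sections is an irreducible variety $W$ with a projective morphism to $\calX_g^n$. It carries an abelian scheme $A$ with sections $x_1,\dots,x_n$. Its {\it base} is its image $M\subset\calA_g$, and we put
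$$
 m(W):=\dim M,\qquad c(W):=d_g-\dim M,\qquad v(W):=\dim W-\dim M.
$$
We call $W$ {\it simple} if the very general fiber of $A$ is simple, and {\it independent} if the $x_i$ are linearly independent over $\ZZ$. Each of these properties holds as soon as it holds at one point of $W$. We call $W$ {\it generic} if it is independent and its monodromy group is Zariski dense in $\Sp_{2g}$. Cutting a generic family by general very ample divisors through a very general point gives a generic family with the same base and with $v=0$.

At a singular point $x$ of a fiber of $\Theta$, the Hessian is a well-defined element $Q(x)\in\Sym^2\EE\otimes\calO(\Theta)_x$. Recall that $\Sym^2\EE=\Omega^1_{\calA_g}$.

\begin{lm}\label{lm:conormal}
Suppose that a section $x$ of a family $W$ is everywhere a singular point of the theta divisor. Then, at a general point of $W$, the quadric $Q(x)$ is conormal to the base.
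\end{lm}
\begin{proof}
Differentiate the identity $\theta(\tau,z)=0$ along $W$, and use $d_z\theta=0$ and (\ref{heat}). At a general point $W$ submerses onto its base.
\end{proof}

Let $P_n\to\calX_g^n$ be the bundle of lines in $\bigoplus_i x_i^*\calO(-\Theta)$, with homogeneous coordinates $t_1,\dots,t_n$, and let $H:=\{t_1\cdots t_n=0\}\subset P_n$. Note that $t_j/t_i$ is a rational section of $x_i^*\calO(\Theta)\otimes x_j^*\calO(-\Theta)$. The {\it variety of relations of length $n$} is the closed subset
$$
 R_n:=\Big\{\text{all }x_i\text{ are singular points of the theta divisor, and }\sum t_iQ(x_i)=0\Big\}
$$
of $P_n$. In particular $R_1\subset\calX_g$ is the locus of triple points.

\section{Outline of approach}
Suppose that $M\subset N_k$ has codimension $c$. By lemma \ref{lm:conormal} the Hessians along the singular locus lie in a vector space of dimension $c$. This leads to a generic family of relations of length about $c/k$. We shorten these relations one point at a time, until only a triple point is left.

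To remove a point we need some $t_j$ to vanish. If $W$ were complete, this would follow from the non-triviality of $x_i^*\Theta-x_j^*\Theta$. But $W$ is not complete, and the zeroes could also lie where the abelian variety splits or where the points collide, which would be useless for us. The class $\lambda_g\lambda_{g-1}$ vanishes on the boundary and on the non-simple loci, and is positive on large generic families (section \ref{sec:lambda}). Collisions are avoided by working where $A$ has a constant elliptic quotient, and fixing the images of the points in it. In section \ref{sec:zero} we obtain in this way a generic divisor of $W$ on which some $t_j$ vanishes.

When we then forget $x_j$, we may lose as many as $f=\dim\Sing\Theta$ further dimensions, and $f$ may grow during the process. However, on a base of codimension $K$ there are new relations of length about $K/f$, and we switch to those if they are shorter. So at length $n$ each step costs at most about $K/n$, and the product $nK$ does not increase (section \ref{sec:length}). It starts at about $c^2/k$. Once $n$ is a small multiple of $g$, the bound $f\le\sqrt{2K}$ of section \ref{sec:generic} controls the remaining steps. If $c^2/k$ were a small multiple of $g^3$, we would thus contradict theorem \ref{thm:triple}.

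Theorem \ref{thm:triple} is proved by induction on $g$, using section \ref{sec:triple}. There the class $\lambda_g\lambda_{g-1}\lambda_{g-2}$ provides a generic degeneration of torus rank one. No semi-abelic varieties of higher torus rank are needed.

\section{Generic families}\label{sec:generic}
\begin{lm}\label{lm:simple}
Let $g\ge6$. A simple independent family with $m(W)>g(g+2)/4$ is generic.
\end{lm}
\begin{proof}
Let $A$ be a very general fiber and $\mathfrak g$ the complex Lie algebra of its Hodge group. Then $m(W)\le\dim\mathfrak g^{-1,1}$. The connected algebraic monodromy group is non-trivial, and is normal in the Hodge group \cite{An}. It therefore suffices to show that $\mathfrak g=\mathfrak{sp}_{2g}$.

If $\op{End}A\ne\ZZ$, the division algebra $\op{End}_\QQ A$ contains a totally real field of degree $e\ge2$ or an imaginary quadratic field, stable under the Rosati involution. Then $\dim\mathfrak g^{-1,1}$ is at most $g(g/e+1)/2$ or $g^2/4$, which is too small.

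So $H^1(A,\CC)$ is a tensor product of irreducible representations $U_i$ of the simple factors of $\mathfrak g$. The Hodge cocharacter has only two weights, so it acts by non-scalars on only one of them, say $U_1$. If there are several factors, then $\dim\mathfrak g^{-1,1}\le(\dim U_1)^2/4\le g^2/4$. If there is one, Satake's list \cite[1.3]{Del} leaves, apart from $\mathfrak{sp}_{2g}$, only exterior powers for $\op{SU}(p,1)$ and spin representations for $\op{SO}(p,2)$. In these cases $\dim\mathfrak g^{-1,1}=p\le2g\le g(g+2)/4$.
\end{proof}

Near a point $p$ of a family we choose a lift to the uniformization, and regard $\tau,z_1,\dots,z_n$ as holomorphic functions on $W$.

\begin{lm}\label{lm:AS}
Let $p$ be a very general point of a generic family $W$. Let $Y\subset\Sym^2\CC^g\times(\CC^g)^n$ be any affine subspace through the lift of $p$, of codimension $e<m(W)$. Then the preimage of $Y$ has pure codimension $e$ in $W$ at $p$.
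\end{lm}
\begin{proof}
By generic smoothness we may assume $W\subset\calX_g^n$. Let $C$ be a component, through the lift of $p$, of the intersection of $Y$ with the preimage of $W$. Let $S$ be the smallest weakly special subvariety of $\calX_g^n$ containing the image of $C$. The mixed Ax-Schanuel theorem \cite[Theorem 1.1]{Ga2}, proved there for all mixed Shimura varieties of Kuga type, gives
$$
 \dim Y+\dim W-\dim C\ge\dim S.
$$
Suppose that $\dim C>\dim W-e$. Then $S\ne\calX_g^n$. Also $\dim C>v(W)$, so the image of $S$ in $\calA_g$ is a weakly special subvariety of positive dimension. It contains a point with Hodge group $\Sp_{2g}$, and thus equals $\calA_g$. A weakly special subvariety dominating $\calA_g$ is a torsion translate of an abelian subscheme \cite[Proposition 1.1]{Ga1}. Hence the points $x_i(p)$ are linearly dependent, which is false for very general $p$.
\end{proof}

\begin{prop}\label{prop:sqrt}
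Let $M\subset\calA_g$ be generic of codimension $c$, and suppose that $\dim\Sing\Theta=f\ge0$ for its general member. Then $\binom{f+1}2\le c$. In particular $f\le\sqrt{2c}$.
\end{prop}
\begin{proof}
Let $\calZ$ be a component of the relative singular locus that dominates $M$ with fibers of dimension $f$. Let $\mu\ge2$ be the multiplicity of the theta divisor at its general point. Some derivative $\psi$ of $\theta$ in $z$, of order $\mu-2$, has non-zero Hessian there. The function $\psi$ satisfies the heat equation, and $\psi$ and $d_z\psi$ vanish on $\calZ$. Its Hessian is therefore conormal to $M$ and annihilates the tangent space to the fiber of $\calZ$. Along a local section of $\calZ\to M$ we write this Hessian as $UU^t$, where $U(\tau)$ is a holomorphic $g\times r$ matrix of rank $r$, and $1\le r\le g-f$. Thus $\tr(U^t\,d\tau\,U)=0$ on an open subset of $M$.

For $\tau$ in this subset and $h\in\CC^*\cdot\op{SO}(r,\CC)$ put
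$$
 \Psi(\tau,h):=(Uh,\ \tau Uh)\in\CC^{g\times r}\times\CC^{g\times r}.
$$
If $(X,X')$ are the coordinates on the target, the form $\tr(X^tdX'-X'^tdX)$ pulls back to $\tr(h^tU^t\,d\tau\,Uh)$. This vanishes because $hh^t$ is a scalar matrix. The differential of the form is symplectic, so $\Psi$ has rank at most $gr$. Put $e:=gr-\binom r2$. All fibers of $\Psi$ then have dimension at least $\dim M-e+1$.

The fiber through $(\tau_0,1)$ projects injectively into the intersection of $M$ with $\{\tau\mid\tau U(\tau_0)=\tau_0U(\tau_0)\}$, an affine subspace of codimension $e$. Lemma \ref{lm:AS} now forces $e\ge\dim M$. Hence $c\ge d_g-e=\binom{g-r+1}2\ge\binom{f+1}2$.
\end{proof}

\section{The top Chern classes of the Hodge bundle}\label{sec:lambda}
Fix a smooth projective toroidal compactification $\overline{\calA}_g$. A {\it good compactification} of a family $W$ is a smooth projective variety $\overline W$ with a morphism to $\overline\calA_g$, such that the preimage of $\calA_g$ is a resolution of $W$ and the boundary has simple normal crossings. We denote this resolution by $W$ again. All intersections are taken in rational (co)homology.

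\begin{lm}\label{lm:vanish}
Let $C\subset\overline W$ be an irreducible closed subvariety. Let $B$ be the abelian part of the semi-abelian variety at its very general point, and $h:=\dim B$. Then $\lambda_i\cap[C]=0$ for $i>h$. If $B$ is not simple, then also $\lambda_h\lambda_{h-1}\cap[C]=0$.
\end{lm}
\begin{proof}
This is well known, cf.~\cite{vdG,CMOP}. After an alteration of $C$, the semi-abelian scheme is an extension of a semi-abelian scheme with generic fiber $B$ by a split torus. This gives the first claim. An isogeny between $B$ and a product extends to the semi-abelian models \cite[Chapter I]{FC}, and splits the Hodge bundle into two summands, of ranks $a$ and $b$. Then
$$
 \lambda_h\lambda_{h-1}=\lambda_a'\lambda''_b\,(\lambda'_a\lambda''_{b-1}+\lambda'_{a-1}\lambda''_b).
$$
This vanishes because the top Chern class of a Hodge bundle has square zero \cite{vdG,EV}.
\end{proof}

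Let $T\in\op{Pic}(\calX_g)_\QQ$ be the class of $\Theta$, normalized to be trivial along the zero section. Then $[\nu]^*T=\nu^2T$, and $T^{g+1}=0$ in the rational Chow ring \cite{DM}. For a section $x$ we write $T(x)$ for $x^*T$, and also for any extension of it to $\overline W$. By lemma \ref{lm:vanish}, the choice of extension does not matter in products containing $\lambda_g$.

\begin{prop}\label{prop:positive}
Let $\Lambda_s:=\lambda_g\lambda_{g-1}\cdots\lambda_{g-s+1}$, where $1\le s\le g$, and let $e$ be its degree. Let $W$ be a generic family with $r$ sections, $v(W)=0$, and $m:=m(W)>e+rg$. Then for $1\le j\le rg$
$$
 \int_{\overline W}\Lambda_s\,\lambda_1^{m-e-j}\,\big(T(x_1)+\dots+T(x_r)\big)^j>0 .
$$
\end{prop}
\begin{proof}
Let $\Omega_s$ and $\omega$ be the Chern forms of the Hodge metric that represent $\Lambda_s$ and $\lambda_1$. Put $\Omega:=\Omega_s\wedge\omega^{m-e-j}$. For an $s$-plane $U\subset\CC^g$, the condition $d\tau\,U=0$ consists of $e$ linear equations. Let $\eta_U$ be their wedge product, scaled to have norm one.

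We claim that at each point $\Omega_s$ is a positive multiple of the average over $U$ of $i^{e^2}\eta_U\wedge\overline\eta_U$. On the Lagrangian Grassmannian, the Lagrangians containing a fixed isotropic $s$-plane form a subvariety whose class is $\Lambda_s$ of the dual tautological bundle. Averaging its current of integration over the compact symplectic group gives the unique invariant form in this class. The claim follows, since the curvatures on dual symmetric spaces differ by a sign. In particular $\Omega$ is strongly semi-positive.

Write $z_i=\tau a_i+a_i'$ with $a_i,a_i'\in\RR^g$, the Betti coordinates. The class $L:=\sum T(x_i)$ has a canonical metric whose curvature is the Betti form $\beta$. This form is semi-positive, satisfies $[\nu]^*\beta=\nu^2\beta$, and its kernel is that of the differential of the Betti coordinates. Consider the real analytic map
$$
 (\tau e_1,\dots,\tau e_s,\ a_1,a_1',\dots,a_r,a'_r)
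$$
on an open subset of $W$, where $e_i$ are the standard basis vectors. Its fibers are preimages of affine subspaces of codimension $e+rg$. By lemma \ref{lm:AS}, it is a submersion at a very general point $p$ of the open set where it has maximal rank. Hence $\beta$ has rank $rg$ on the subspace $\{d\tau\,e_1=\dots=d\tau\,e_s=0\}$ of $T_pW$, which has codimension $e$. So $\Omega\wedge\beta^j>0$ at $p$.

It remains to compare this with the intersection number. For suitable $a,b>0$ the class $b(L+a\lambda_1)$ gives a projective embedding of $\calX_g^r$. The Fubini-Study form pulls back to $b(\beta+a\omega+dd^c\phi)$ for a smooth function $\phi$. Compose the embedding with $[\nu]$, and take the preimage in $W$ of a general linear subspace of codimension $j$. Up to boundary terms, its closure has class $b^j(\nu^2L+a\lambda_1)^j$. The degree of $\Lambda_s\lambda_1^{m-e-j}$ on this closure is the integral of $\Omega$ over it, because Chern forms of the Hodge metric compute the Chern numbers of the canonical extension (\cite{Mu1}, \cite[Theorem 5.20]{Ko}). Averaging over the linear subspaces gives
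$$
 \int_{\overline W}\Lambda_s\lambda_1^{m-e-j}\Big(L+\frac a{\nu^2}\lambda_1\Big)^j
 =\int_W\Omega\wedge\Big(\beta+\frac a{\nu^2}\,\omega+dd^c\,\frac{\phi\circ[\nu]}{\nu^2}\Big)^j .
$$
The integrand on the right is non-negative. We may thus bound the integral from below by inserting a cut-off function $\chi$ supported near $p$. The functions $\phi\circ[\nu]$ are uniformly bounded there, so the plurisubharmonic local potentials converge uniformly as $\nu\to\infty$. By the continuity of Monge-Amp\`ere operators, the lower bound tends to $\int\chi\,\Omega\wedge\beta^j>0$.
\end{proof}

\section{Removing a point from a relation}\label{sec:zero}
\begin{lm}\label{lm:slice}
Let $W$ be a generic family with $n\ge2$ sections and $m(W)\ge5g$. Let $W^\circ\subset W$ be dense and Zariski open, and let $y_1,\dots,y_l$ be non-zero integral combinations of the $x_i$. Then there exist an irreducible variety $W_1$ of dimension $\dim W-g$, a finite morphism $W_1\to W$ whose image meets $W^\circ$, an elliptic curve $E$, and an isogeny
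$$
 (\pi,\pi'):A_{W_1}\to E\times B
$$
with the following properties.
\begin{enumerate}
\item The abelian scheme $B$ comes from a projective morphism $W_1\to\calA_{g-1}$, and the polarization of $A$ is a positive rational combination of those of $E$ and $B$.
\item No $\pi(y_\alpha)$ vanishes identically.
\item The family $(B,\pi'x_1,\pi'x_2)$ is simple and independent.
\end{enumerate}
\end{lm}
\begin{proof}
Take a very general $p\in W^\circ$. Let $y_\alpha^{(1)}$ be the first coordinate of the combination of the $z_i$ that lifts $y_\alpha$. By lemma \ref{lm:AS} and semicontinuity, all fibers near $p$ of the maps
$$
 \tau e_1,\qquad(\tau e_1,\,y_\alpha^{(1)}),\qquad(\tau e_1,\tau e_2,\tau e_3,z_1,z_2)
$$
have pure codimension $g$, $g+1$ and $5g-3$ respectively. The first map is thus open, and takes a value $\rho\in\QQ(i)^g$. Let $C$ be a local irreducible component of the fiber over $\rho$.

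On $\calH_\rho:=\{\tau\in\calH_g\mid\tau e_1=\rho\}$, the first coordinate of $\CC^g$ induces a surjection $\pi$ from $A$ to $E:=\CC/(\ZZ+\sum\ZZ\rho_j)$. The domain $\calH_\rho$ is the Siegel space of genus $g-1$ that parameterizes the complementary factor. A suitable arithmetic quotient $S$ of it is therefore finite over both $\calA_g$ and $\calA_{g-1}$, and carries an isogeny satisfying (1). Let $W_1$ be the component of $W\times_{\calA_g}S$ containing $C$. The function $y_\alpha^{(1)}$ is non-constant on $C$, which gives (2).

For (3), note that $(\tau e_2,\tau e_3,z_1,z_2)$ has the maximal possible rank $4g-3$ at a general point of $C$. If $B$ were not simple, the tangent vectors $d\tau$ there would lie in $\Sym^2V'\oplus\Sym^2V''$, with $V',V''\ne0$ and $\dim V'+\dim V''=g-1$. The map $(\tau e_2,\tau e_3)$ would then have rank at most
$$
 (2\dim V'-1)+(2\dim V''-1)=2g-4,
$$
instead of $2g-3$. Next suppose that $a_1x_1+a_2x_2\in\ker\pi'$ with $(a_1,a_2)\neq0$. Then on $C$
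$$
 a_1z_1+a_2z_2=\tau\mu+\mu'+t\,(\tau\nu+\nu')
$$
for fixed rational vectors $\mu,\mu',\nu,\nu'$ and a function $t$. The first three coordinates of $a_1z_1+a_2z_2$ are then determined by $\tau e_2$, $\tau e_3$ and $t$. This again contradicts maximal rank.
\end{proof}

\begin{prop}\label{prop:zero}
Let $n\ge2$, let $W\subset P_n$ be a closed generic subvariety, and put $m:=m(W)$.
\begin{enumerate}
\item[(a)] If $m\ge g^2/4+5g+n$, then $W\cap H$ has a generic irreducible component $W'$ with $m(W')\ge m-n-2g$.
\item[(b)] If $m\ge g^2/4+5g$ and $v(W)>n+g$, then $W\cap H$ has a generic irreducible component $W'$ with $m(W')=m$.
\end{enumerate}
In both cases $\dim W'\ge\dim W-1$.
\end{prop}
\begin{proof}
The last claim holds because $H$ is a Cartier divisor. We may assume that $W\not\subset H$. Note that the hypotheses force $g\ge18$. On each component of $W\cap H$ that is not independent, some non-zero combination $y_\alpha$ of the $x_i$ vanishes. We apply lemma \ref{lm:slice} to these $y_\alpha$. We choose $W^\circ$ to be disjoint from $H$, to lie outside the bases of all components of $W\cap H$ that do not dominate the base of $W$, and so that the fibers of $W^\circ\to\calA_g$ have dimension $v(W)$.

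\smallskip
(b) Suppose that the assertion fails. Choose a point of $W_1$ over $W^\circ$ at which all $\pi(y_\alpha)\ne0$. Since $v(W)>n+g$, the fiber of $W\to\calA_g$ contains a complete curve through this point on which $x_1$ and all the $\pi(x_i)$ are constant. No $y_\alpha$ has a zero on this curve, so the curve misses $H$. Hence all the $x_i^*\Theta$ have the same degree on it, namely zero, and all the $x_i$ are constant. The curve thus lies in a torus $(\CC^*)^{n-1}$, which is absurd.

\smallskip
(a) Suppose that the assertion fails. By lemma \ref{lm:simple}, every component $W'$ of $W\cap H$ is then dependent, or non-simple, or satisfies $m(W')<m-n-2g$.

Put $h:=g-1$. Let $F$ be the component, through a very general point of $W_1$, of the fiber of
$$
 (\pi x_1,\dots,\pi x_n):W_1\to E^n.
$$
It misses all the dependent components. As $\dim F\ge\dim W-g-n$, we have $m(F)\ge m-g-n\ge g^2/4+4g$. By lemmas \ref{lm:slice} and \ref{lm:simple}, the family $(B,\pi'x_1,\pi'x_2)$ over $F$ is generic of genus $h$. We cut $F$ down so that $v(F)=0$, and choose a good compactification $\overline F\to\overline\calA_h$. In the rest of the proof the classes $\lambda_i$ refer to $B$.

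Write $T_i:=T(\pi'x_i)$. Since the $\pi(x_i)$ are constant on $F$, the divisor of $t_2/t_1$ on $F$ represents a positive multiple of $T_1-T_2$. Consider the class
$$
 \Lambda:=\lambda_h\lambda_{h-1}\lambda_1^{m(F)-3h},\qquad\deg\Lambda=m(F)-g\ge m-n-2g.
$$
We claim that $\Lambda\cap[\overline D]=0$ for every component $D$ of this divisor. Indeed, $D$ maps into an independent component $W'$ of $W\cap H$. If $m(W')<m-n-2g$, the image of $\overline D$ in $\overline\calA_h$ has dimension less than $\deg\Lambda$, and the claim is clear. Otherwise $W'$ is not simple. It then lies over the closed locus $\Sigma$ of ppav having an abelian subvariety of a certain dimension, different from $0$ and $g$, and of a certain degree. The base of $W$ is not contained in $\Sigma$. There are finitely many such $W'$, so we may assume that $W^\circ$ was chosen to lie outside all these loci $\Sigma$.

Suppose that $B$ were simple at some point of $D$. The only non-trivial abelian subvarieties of $A$ at that point are the identity components of $\ker\pi$ and $\ker\pi'$. Both deform over all of $F$, so $F$ would lie over $\Sigma$, contrary to its choice. Hence $B$ is non-simple along $D$, and lemma \ref{lm:vanish} proves the claim.

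The class $\Lambda$ also vanishes on the boundary of $\overline F$. Thus $\Lambda T_1=\Lambda T_2$, and
$$
 \int_{\overline F}\Lambda\,(T_1+T_2)^{h+1}=2^{h+1}\int_{\overline F}\Lambda\,T_1^{h+1}=0,
$$
since $T_1^{h+1}$ is supported on the boundary. As $m(F)>4h-1$, this contradicts proposition \ref{prop:positive} with $s=r=2$ and $j=h+1$.
\end{proof}

\section{Triple points and degenerations of torus rank one}\label{sec:triple}
Let $\partial$ be the class of the boundary of $\overline\calA_g$. On the partial compactification, where the torus rank is at most one, the boundary parameterizes pairs $(B,b)$ with $B\in\calA_{g-1}$ and $b\in B$. Its normal bundle is a negative multiple of $T(b)$, and the locus $\{b=0\}$ in it has class $T(b)^{g-1}/(g-1)!$; see \cite{Mu2,GZ}. Ekedahl and van der Geer \cite{EG} proved that on the partial compactification $\lambda_g$ is a non-zero multiple of the class of $\{b=0\}$. Therefore
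\begin{equation}\label{EG}
 \lambda_g=\epsilon\,\partial^{\,g}\quad\text{on the partial compactification, for some }\epsilon\in\QQ^*.
\end{equation}

Let $W$ be a family with one section $x$, and let $\overline W$ be a good compactification. Near a boundary point of torus rank one, a suitable symplectic basis gives
$$
 \tau=\begin{pmatrix}\tau_{11}&b^t\\ b&\tau'\end{pmatrix},\qquad q:=\exp(2\pi i\tau_{11}).
$$
Here $\tau'$, $b$ and $q^{1/8}$ are holomorphic, and $q$ vanishes exactly on the boundary. Away from the boundary, $A$ is covered by
$$
 G:=\CC^g/\ZZ e_1=\CC^*\times\CC^{g-1},
$$
the quotient of its Lie algebra by the vanishing cycle. The section $x$ lifts locally to a section $(u,z')$ of $G$, with $u$ meromorphic and $z'$ holomorphic along the boundary. At a general boundary point this is the N\'eron extension property, and elsewhere it then follows from Hartogs' theorem. We also regard $z'$ and $b$ as points of the ppav $B$ with period matrix $\tau'$.

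\begin{lm}\label{lm:boundary}
Suppose that $W$ is generic, $v(W)=0$, and $m:=m(W)>4g-3$. Then $\overline W$ has a boundary divisor $D$ of torus rank one whose image in $\overline\calA_g$ has dimension at least $m-2$, and at whose very general point $B$ is simple and $z',b\in B$ are linearly independent.
\end{lm}
\begin{proof}
Put $\alpha:=\lambda_{g-1}\lambda_{g-2}\,\partial^{\,g-1}\lambda_1^{m-3g+2}$, a class of degree $m-2$. By proposition \ref{prop:positive} with $s=3$ and $r=j=1$, together with (\ref{EG}) and lemma \ref{lm:vanish}, we have
\begin{equation}\label{nonzero}
 \int_{\overline W}\alpha\cdot\partial\cdot T(x)\ne0
\end{equation}
for every extension of $T(x)$ to $\overline W$.

Call an irreducible closed subvariety $C$ of the boundary {\it negligible} if one of the following holds: its torus rank is at least two; $B$ is not simple on it; $b$ is torsion on it; its image in $\overline\calA_g$ has dimension less than $m-2$. Subvarieties of a negligible subvariety are negligible. Moreover $\alpha\cap[C]=0$ if $C$ is negligible. In the first two cases this is lemma \ref{lm:vanish}, and in the last it is clear. In the third case $\partial\cap[C]$ is supported in torus rank at least two.

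Let $\Delta$ be the union of the locus of torus rank at least two, the negligible boundary divisors, and the negligible components of the pairwise intersections of boundary divisors. Let $U$ be the complement of $\Delta$ in the boundary. Suppose that the lemma fails. Then there is an integer $\nu>0$ such that $\nu z'\in\ZZ b$ in $B$ along every boundary divisor meeting $U$. On such a divisor $b$ is not torsion. Hence, near any of its points in $U$, the section $\nu x$ has a unique lift to $G$ whose $\CC^{g-1}$-component vanishes on the divisor. Where two divisors meet in $U$ the two lifts agree, because $b$ is not torsion on the intersection either. So these local lifts patch together: there is a neighborhood $\calN$ of $U$ in $\overline W\setminus\Delta$ such that $\nu x$ lifts to $G$ over $\calN\cap W$.

The fibers of $G$ are homotopy equivalent to circles. Thus $[2]^*$ has only the eigenvalues $1$ and $2$ on the rational cohomology of the total space of $G$ over $\calN\cap W$. Since $[2]^*T=4T$, the class $T$ pulls back to zero there. It follows that $T(x)=\nu^{-2}T(\nu x)$ vanishes in $H^2(\calN\cap W,\QQ)$. By the Mayer-Vietoris sequence it extends to a class on $W\cup\calN=\overline W\setminus\Delta$ that vanishes on $\calN$. Any two extensions differ by a combination of boundary divisors. We can therefore extend $T(x)$ to a $\QQ$-divisor on $\overline W$ whose class vanishes on $U$.

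For this extension and any boundary divisor $D$, the class $T(x)\cap[D]$ is a combination of subvarieties of $\Delta$. So $\alpha\cdot D\cdot T(x)=0$ for all $D$, contradicting (\ref{nonzero}).
\end{proof}

\begin{prop}\label{prop:descend}
Put $h:=g-1$. Let $M\subset\calA_g$ be generic of dimension $m$, with $m-g-1\ge h^2/4+5h+2$. Suppose that its very general member has a non-torsion triple point. Then there is a generic $M'\subset\calA_h$ whose very general member has a non-torsion triple point, and such that
$$
 \dim M'\ge m-3-2\sqrt{2\codim M'}.
$$
\end{prop}
\begin{proof}
Choose a generic family $W$ with base $M$ and $v(W)=0$ whose section $x$ is a triple point. Take $D$ as in lemma \ref{lm:boundary}, and work near a general point of $D$. The change of symplectic basis may translate the theta divisor by a two-torsion point. We absorb this translation into $x$, which does not affect the independence of $z'$ and $b$. With $\vartheta:=\theta(\tau',\cdot)$, the expansion of the theta function is (cf.~\cite{Mu2}, \cite[Section 4]{GH})
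$$
 \theta=\sum_{j\in\ZZ}q^{j^2/2}u^j\,\vartheta(z'+jb).
$$
That $x$ is a triple point means that
\begin{equation}\label{triple}
 \sum_{j\in\ZZ}P(j)\,q^{j^2/2}u^j\,\partial^\mu\vartheta(z'+jb)=0
\end{equation}
for all polynomials $P$ and multi-indices $\mu$ with $\deg P+|\mu|\le2$. Put $y:=\ord_Du/\ord_Dq$. After changing the lift, and replacing $x$ by $-x$ if necessary, we may assume that $-1/2\le y\le0$. The factor $q^{j^2/2}u^j$ has order $(j^2/2+jy)\ord_Dq$ along $D$. We take the terms of lowest order in (\ref{triple}), and obtain the following identities on $D$.

\smallskip
{\it Case $-1/2<y<0$.} The choice $P=1$ shows that $z'$ is a triple point of $\vartheta$. The choice $P=j$ shows that $z'+b$ is a singular point.

{\it Case $y=-1/2$.} The choices $P=j$ and $P=j-1$ show that $z'+b$ and $z'$ are singular points. The choice $P=1$ gives a relation between their Hessians. Thus the pair $(z',z'+b)$ lifts to $R_2$.

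{\it Case $y=0$.} The choice $P=1$ shows that $z'$ is a triple point. The choices $P=j(j\pm1)$ give $\vartheta(z'\pm b)=0$, and $P=j$ gives $u\,d\vartheta(z'+b)=u^{-1}d\vartheta(z'-b)$. Thus $(z'+b,z'-b)$ lifts to the closed subset of $P_2$ on which $x_1,x_2\in\Theta$, $t_1d\vartheta(x_1)+t_2d\vartheta(x_2)=0$, and $x_1+x_2=2x_0$ for some triple point $x_0$.

\smallskip
Let $V$ be the Zariski closure of the image of the germ of $D$, taken in $\calX_h^2$ in the first case and in $P_2$ in the other two. Then $V$ is simple and independent, $\dim V\ge m-2$, and $m(V)\ge m-g-1$. By lemma \ref{lm:simple} it is generic. In the last two cases proposition \ref{prop:zero}(a) gives a generic subvariety of codimension at most one in $V$ on which, say, $t_2=0$. In the second case $x_1$ is then a triple point, and $x_2$ is singular. In the third case $x_1$ is singular, and we pass to the pair $(x_0,x_1)$, which determines $x_2$.

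In all cases we have found a generic subvariety of $\calX_h^2$, of dimension at least $m-3$, that parameterizes a triple point and a singular point. Let $M'$ be its base. By proposition \ref{prop:sqrt} its general fiber over $M'$ has dimension at most $2\sqrt{2\codim M'}$.
\end{proof}

\section{Relations of decreasing length}\label{sec:length}
\begin{lm}\label{lm:restart}
Let $M\subset\calA_g$ be generic of codimension $c$, with $\dim M\ge g^2/4+5g$. Suppose that $\dim\Sing\Theta=f\ge1$ for its general member. Let $n\ge1$ satisfy $(n+1)f>c+g+1$. Then there is a closed generic $W\subset R_n$ with base $M$ and
$$
 v(W)\ge n(f+1)-c-1.
$$
\end{lm}
\begin{proof}
Suppose first that $n>c$. Choose an open part of the relative singular locus that is smooth of relative dimension $f$ over $M$, and take a component of its $n$-th fiber power. On this component each $x_i$ can be moved with the others kept fixed, so the $x_i$ are independent. By lemma \ref{lm:conormal}, the relations among the $Q(x_i)$ at a general point form a projective space of dimension at least $n-c-1$. We take for $W$ the closure of the resulting projective bundle.

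For smaller $n$ we use descending induction. Let $W\subset R_{n+1}$ be as in the statement. Then $v(W)\ge(n+1)(f+1)-c-1>n+1+g$. Proposition \ref{prop:zero}(b) gives a generic $W'\subset W$ with base $M$ on which some $t_j$ vanishes. Forgetting $x_j$ maps $W'$ to $R_n$, and in total we have lost at most $1+f$ dimensions.
\end{proof}

For integers $n\ge1$ and $K\ge0$, let $S(n,K)$ denote the following statement: {\it there is a closed generic subvariety $W\subset R_n$ with}
$$
 c(W)\le K\qquad\text{\it and}\qquad\dim W\ge d_g-K+2n+3g.
$$
Clearly $S(n,K)$ implies $S(n,K+1)$.

\begin{lm}\label{lm:step}
Let $n\ge2$ and $d_g-K\ge g^2/4+5g+n$. Then $S(n,K)$ implies $S(n-1,K+e)$, where
$$
 e:=\Big\lfloor\min\Big\{\frac{K+3g}{n-1},\ \sqrt{2K}\Big\}\Big\rfloor.
$$
\end{lm}
\begin{proof}
Let $W$ be as in $S(n,K)$. We first find a generic component $W'$ of $W\cap H$ with $c(W')\le K$. If $v(W)>n+g$, proposition \ref{prop:zero}(b) provides one. Otherwise
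$$
 c(W)=d_g-\dim W+v(W)\le K-n-2g,
$$
and we use proposition \ref{prop:zero}(a). Let $M'$ be the base of $W'$, and let $f=\dim\Sing\Theta$ for its general member.

If $(n-1)(f-1)>K+3g$, lemma \ref{lm:restart} gives a generic subvariety of $R_{n-1}$ with base $M'$. Its dimension is at least
$$
 d_g-2K-1+(n-1)(f+1)\ge d_g-K+2(n-1)+3g,
$$
so even $S(n-1,K)$ holds.

Otherwise $f-1\le e$, by proposition \ref{prop:sqrt}. Some $t_j$ vanishes on $W'$, and we forget $x_j$. The image is a closed generic subvariety of $R_{n-1}$ with base $M'$. Its dimension is at least
$$
 \dim W-1-f\ge d_g-(K+f-1)+2(n-1)+3g,
$$
which gives $S(n-1,K+e)$.
\end{proof}

\section{Proofs of the main theorems}
Throughout this section we may take $M$ to be closed, and we put $c:=\codim M$.

\begin{proof}[Proof of theorem \ref{thm:triple}]
Put $a:=\frac25(g-20)$. We show that $2c\ge a^2$ by induction on $g$, the case $g=20$ being trivial. Suppose that $g\ge21$ and $2c<a^2$, and put $h:=g-1$. Then $M$ is generic by lemma \ref{lm:simple}. Since $h\ge20$, we have
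$$
 c\le\tfrac14(h-19)^2\le\tfrac14h(h-18)-3,
$$
and this is equivalent to the numerical hypothesis of proposition \ref{prop:descend}. Let $M'\subset\calA_h$ be given by that proposition, and put $\sigma:=\sqrt{2\codim M'}$. Its inequality becomes $\sigma^2/2\le c-g+3+2\sigma$, that is,
$$
 2c\ge(\sigma-2)^2+2g-10.
$$
If $a<2.4$, this already gives $2c>a^2$. Otherwise the inductive hypothesis $\sigma\ge a-0.4$ gives
$$
 2c\ge(a-2.4)^2+2g-10\ge a^2-1.92\,(g-20)+2g-10>a^2.
$$
In both cases we have a contradiction.
\end{proof}

\begin{prop}\label{prop:norelation}
Let $g>200$. If $n\le K\le g^2/40$ and $n(K+3g)\le g^3/242$, then $S(n,K)$ is false.
\end{prop}
\begin{proof}
Put $K_n:=K$, and for $j=n,\dots,2$ define
$$
 K_{j-1}:=K_j+\Big\lfloor\min\Big\{\frac{K_j+3g}{j-1},\ \sqrt{2K_j}\Big\}\Big\rfloor.
$$
The two terms of the minimum give
$$
 (j-1)(K_{j-1}+3g)\le j(K_j+3g),\qquad\sqrt{2K_{j-1}}\le\sqrt{2K_j}+1.
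$$
Let $l:=\min(n,\lceil g/8\rceil)$. If $l=n$, then $2K_l\le g^2/20$. Otherwise the first inequality gives $2K_l\le\frac{16}{242}g^2-6g\le(0.26g-11)^2$. In both cases $\sqrt{2K_l}\le0.275g-8$. As $l-1<g/8$, the second inequality now gives
$$
 \sqrt{2K_1}<0.4g-8.
$$
In particular $K_j+j<0.105g^2$ for all $j$, so lemma \ref{lm:step} applies at every step. Hence $S(n,K)$ implies $S(1,K_1)$. This is a generic family of triple points whose base has codimension at most $K_1<\frac2{25}(g-20)^2$. Its section is non-torsion, so theorem \ref{thm:triple} excludes it.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Put $\gamma:=\sqrt{kg^3}/22$, and suppose that $c<\gamma-2g$. Since $\gamma\le g^2/22$, we have $g>44$, and $M$ is generic by lemma \ref{lm:simple}. Proposition \ref{prop:sqrt} gives $c\ge k^2/2$. Writing $k=w^2g$, we get
$$
 2g<\gamma-\frac{k^2}2=\Big(\frac w{22}-\frac{w^4}2\Big)g^2\le\frac{g^2}{100}.
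$$
Hence $g>200$ and $w<0.45$. In particular $\gamma<0.0205g^2$ and $k<0.21g$.

Let $n:=\lfloor(c+g+1)/k\rfloor\ge1$, so that $nk\ge c+g+2-k$. Lemma \ref{lm:restart} gives a generic $W\subset R_n$ with base $M$ and
$$
 \dim W\ge d_g-2c-1+n(k+1)\ge d_g-c+g+1-k+n.
$$
Thus $S(n,K)$ holds for $K:=c+2g+n+k-1$. We have
$$
 n\le K<\gamma+\frac\gamma k+k<0.0205g^2+\frac{g^{3/2}}{22}+0.21g<\frac{g^2}{40}.
$$
Moreover $n+k-1\le nk\le c+g+1$, and so
$$
 n(K+3g)\le\frac{(c+g+1)(2c+6g+1)}k\le\frac{2(c+2g)^2}k<\frac{2\gamma^2}k=\frac{g^3}{242}.
$$
The middle inequality here amounts to $3c+7g+1\le2g^2$. This contradicts proposition \ref{prop:norelation}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:nodes}]
We may assume that $n\ge1$, so that $g>729$. Suppose that $c<n$. Then $M$ is generic by lemma \ref{lm:simple}. By hypothesis, some component of the $n$-th fiber power of the relative singular locus dominates $M$ and is independent. By lemma \ref{lm:conormal} its $n$ Hessians are linearly dependent. So there is a generic $W\subset R_n$ with base $M$, and $S(n,K)$ holds for $K:=3n+3g$. But $K\le g^{3/2}/9\le g^2/40$, and
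$$
 n(K+3g)\le3(n+g)^2\le g^3/243.
$$
This contradicts proposition \ref{prop:norelation}.
\end{proof}

\begin{rem}\label{rem:exponent}
The exponent $3/2$ comes from the loss of $f$ dimensions when a point is forgotten in lemma \ref{lm:step}. If this loss could be bounded in terms of $k$ alone, the same argument would give a bound quadratic in $g$ for every fixed $k\ge1$. We have not been able to rule out that the singular locus keeps growing along the divisors produced by proposition \ref{prop:zero}.
\end{rem}

\begin{thebibliography}{GMST}
\bibitem[An]{An} Y.~Andr\'e, {\it Mumford-Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).
\bibitem[ACZ]{ACZ} Y.~Andr\'e, P.~Corvaja, U.~Zannier, {\it The Betti map associated to a section of an abelian scheme}, with an appendix by Z.~Gao, Invent. Math. 222 (2020).
\bibitem[AM]{AM} A.~Andreotti, A.~Mayer, {\it On period relations for abelian integrals on algebraic curves}, Ann. Scuola Norm. Sup. Pisa 21 (1967).
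\bibitem[Be]{Be} A.~Beauville, {\it Prym varieties and the Schottky problem}, Invent. Math. 41 (1977).
\bibitem[CMOP]{CMOP} S.~Canning, S.~Molcho, D.~Oprea, R.~Pandharipande, {\it Tautological projection for cycles on the moduli space of abelian varieties}, arXiv:2401.15768.
\bibitem[CG1]{CG1} C.~Ciliberto, G.~van der Geer, {\it The moduli space of abelian varieties and the singularities of the theta divisor}, Surveys in Differential Geometry VII (2000).
\bibitem[CG2]{CG2} C.~Ciliberto, G.~van der Geer, {\it Andreotti-Mayer loci and the Schottky problem}, Doc. Math. 13 (2008).
\bibitem[CP]{CP} E.~Colombo, G.~P.~Pirola, {\it Some density results for curves with non-simple jacobians}, Math. Ann. 288 (1990).
\bibitem[De]{De} O.~Debarre, {\it Le lieu des vari\'et\'es ab\'eliennes dont le diviseur th\^eta est singulier a deux composantes}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992).
\bibitem[Del]{Del} P.~Deligne, {\it Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. 33, part 2 (1979).
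\bibitem[DM]{DM} C.~Deninger, J.~Murre, {\it Motivic decomposition of abelian schemes and the Fourier transform}, J. Reine Angew. Math. 422 (1991).
\bibitem[EL]{EL} L.~Ein, R.~Lazarsfeld, {\it Singularities of theta divisors and the birational geometry of irregular varieties}, J. Amer. Math. Soc. 10 (1997).
\bibitem[EG]{EG} T.~Ekedahl, G.~van der Geer, {\it Cycles representing the top Chern class of the Hodge bundle on the moduli space of abelian varieties}, Duke Math. J. 129 (2005).
\bibitem[EV]{EV} H.~Esnault, E.~Viehweg, {\it Chern classes of Gauss-Manin bundles of weight 1 vanish}, K-Theory 26 (2002).
\bibitem[FC]{FC} G.~Faltings, C.-L.~Chai, {\it Degeneration of abelian varieties}, Springer, 1990.
\bibitem[Ga1]{Ga1} Z.~Gao, {\it A special point problem of Andr\'e-Pink-Zannier in the universal family of abelian varieties}, Ann. Sc. Norm. Super. Pisa 17 (2017).
\bibitem[Ga2]{Ga2} Z.~Gao, {\it Mixed Ax-Schanuel for the universal abelian varieties and some applications}, Compos. Math. 156 (2020).
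\bibitem[vdG]{vdG} G.~van der Geer, {\it Cycles on the moduli space of abelian varieties}, in: Moduli of curves and abelian varieties, Vieweg, 1999.
\bibitem[GH]{GH} S.~Grushevsky, K.~Hulek, {\it Principally polarized semi-abelic varieties of small torus rank, and the Andreotti-Mayer loci}, arXiv:1103.1858.
\bibitem[GMST]{GMST} S.~Grushevsky, G.~Mondello, R.~Salvati Manni, J.~Tsimerman, {\it Compact subvarieties of the moduli space of complex abelian varieties}, arXiv:2404.06009.
\bibitem[GSM]{GSM} S.~Grushevsky, R.~Salvati Manni, {\it The loci of abelian varieties with points of high multiplicity on the theta divisor}, Geom. Dedicata 139 (2009).
\bibitem[GZ]{GZ} S.~Grushevsky, D.~Zakharov, {\it The zero section of the universal semiabelian variety, and the double ramification cycle}, Duke Math. J. 163 (2014).
\bibitem[HJ]{HJ} S.~Huang, Z.~Jiang, {\it GV-subschemes and hyperelliptic Jacobians}, arXiv:2611.15799.
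\bibitem[Ko]{Ko} J.~Koll\'ar, {\it Subadditivity of the Kodaira dimension: fibers of general type}, Adv. Stud. Pure Math. 10 (1987).
\bibitem[MP]{MP} F.~Meng, M.~Popa, {\it Generic vanishing and singularities of theta divisors}, arXiv:2611.24361.
\bibitem[MPT]{MPT} N.~Mok, J.~Pila, J.~Tsimerman, {\it Ax-Schanuel for Shimura varieties}, Ann. of Math. 189 (2019).
\bibitem[Mu1]{Mu1} D.~Mumford, {\it Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977).
\bibitem[Mu2]{Mu2} D.~Mumford, {\it On the Kodaira dimension of the Siegel modular variety}, Lecture Notes in Math. 997 (1983).
\bibitem[Za]{Za} F.~Zak, {\it Tangents and secants of algebraic varieties}, Amer. Math. Soc., 1993.
\end{thebibliography}

\end{document}
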